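\documentclass[11pt, oneside]{article}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}

\newcommand{\re}{\mathop{\mathrm{Re}}}
\newcommand{\im}{\mathop{\mathrm{Im}}}
\newcommand{\tr}{\mathop{\mathrm{Tr}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\So}{\mathfrak{S}^1}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}

\title{Large data modified scattering for infinitely many particle systems with Coulomb interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the long time behavior of every solution with finite energy and finite variance to the Hartree equation for density operators with the Coulomb repulsion in dimensions $d\ge3$. The solution approaches, in the trace norm and in the energy norm, a free evolution with a logarithmic phase correction. There is no assumption on its size, symmetry or rank, and scaling-critical electromagnetic potentials are allowed. To our knowledge the result is new even for a single Hartree equation without potentials. The proof is based on an entropy bound, which we deduce from the dissipation in the pseudo-conformal law. We also obtain large data asymptotics for the Hartree-Fock equation. Finally, for repulsive interactions of very short range, we prove large data scattering with bounds that are uniform in the number of fermions.
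\end{abstract}

\section{Introduction}\label{sec:intro}

We study the behavior as $t\to\infty$ of solutions to the Hartree equation
\begin{align}
\left\{
\begin{array}{l}
i\partial_t \gamma=[H+w*\rho_{\gamma},\gamma], \\
\gamma(0)=\gamma_0.
\end{array}
\right.
\tag{H}\label{H}
\end{align}
The unknown $\gamma$ is a nonnegative operator on $L^2(\R^d)$, in general of infinite rank, and $\rho_\gamma(x)=\gamma(x,x)$ is its density. The one-particle Hamiltonian $H$ is a Schr\"odinger operator with electromagnetic potentials. Our main interest is the Coulomb repulsion $w=|x|^{-1}$. If $\gamma$ has rank one and $H=-\Delta$, then \eqref{H} becomes
\begin{align}
i\partial_t u=-\Delta u+(|x|^{-1}*|u|^2)u, \label{SP}
\end{align}
which for $d=3$ is the Schr\"odinger-Poisson system.

Our aim is to prove asymptotic completeness for this problem without a smallness condition. For $H=-\Delta$ we show that every solution with finite energy and finite variance satisfies
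\[
\left\|\gamma(t)-e^{-iS(t,D)}\gamma_+e^{iS(t,D)}\right\|_{\So}\lesssim (\log t)^{-1/2},\qquad
S(t,\xi)=t|\xi|^2+\frac{\log t}{2}\,(|\cdot|^{-1}*n_{\gamma_+})(\xi)
\]
for a unique operator $\gamma_+$, whose momentum density is denoted by $n_{\gamma_+}$. The same holds in the presence of potentials of inverse square type, scaling-critical magnetic potentials and, after a change of $S$, a repulsive external Coulomb potential.

The Cauchy problem for \eqref{H} has been studied by means of the orthonormal Strichartz estimates of Frank-Lewin-Lieb-Seiringer \cite{FLLS} and Frank-Sabin \cite{FS}; see also Lewin-Sabin \cite{LS}. Hoshiya \cite{Ho} extended these estimates to Schr\"odinger operators with potentials and deduced global existence for \eqref{H} with large data. For the free Laplacian, the endpoint and the other remaining cases of the estimates were recently settled in \cite{HT}, \cite{GHT}. This theory does not describe the solutions of the Coulomb problem as $t\to\infty$. The mean field of an outgoing wave decays only like $1/t$, so it is not an integrable perturbation.

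Indeed, nonzero solutions of \eqref{SP} are not asymptotically free (Glassey \cite{Gl}, Hayashi-Tsutsumi \cite{HaT}), and a phase correction of the kind introduced by Dollard \cite{Do} is needed. Modified wave operators, which produce a solution from a given asymptotic state, were constructed by Ginibre-Ozawa \cite{GO} for small states, and by Ginibre-Velo \cite{GV} and Nakanishi \cite{Na} for large states. The converse question is whether a given solution has an asymptotic state. It was answered for small data by Hayashi-Naumkin \cite{HN}; see also Kato-Pusateri \cite{KP}. Nguyen-You \cite{NY} treated operators of infinite rank near the vacuum. For modified scattering of Hartree-Fock systems we refer to Wada \cite{Wa} and Kawamoto-Lee-Yang-You \cite{KLYY}.

For large data, the pseudo-conformal law gives decay estimates that are slower than the free ones (\cite{DF}, \cite{HO}, \cite{IZL}). Combining this law with the duality argument of Tsutsumi-Yajima \cite{TY}, Hayashi-Tsutsumi \cite{HaT} proved scattering in $L^2$ for large data when $w=|x|^{-a}$ and $a>1$. We know of no earlier result that gives the asymptotic behavior of general large solutions in the Coulomb case $a=1$, even for \eqref{SP}.

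For short range interactions, one also wants estimates that remain valid when the number $N=\hbar^{-d}$ of fermions tends to infinity. Such estimates were proved for small data by Lafleche \cite{La} and by Hadama-Hong \cite{HH}. We prove decay at the free rate and scattering for large data, uniformly in $N$, for repulsive interactions of very short range such as the Yukawa potential.

Let us describe the proof in the Coulomb case. Write $u(t,x)=(2it)^{-d/2}e^{i|x|^2/4t}v(t,x/2t)$. The pseudo-conformal law gives $\|\nabla v(t)\|_2^2\lesssim t$. This bound is borderline for the argument of \cite{TY}. It also allows $|v|^2$ to concentrate, and then the gradient of the phase correction is out of control. However, the same law contains a dissipation term, which yields
\[
\int_1^\infty\|\nabla v(t)\|_2^2\,\frac{dt}{t^2}<\infty .
\]
The key observation is that this integral bounds the total variation in time of the entropy of $|v|^2$. The computation is the familiar one from transport theory: the change of the entropy is at most the geometric mean of the Fisher information and the kinetic energy. Here both are dominated by $\|\nabla v\|_2^2$. It follows that $|v|^2$ is uniformly integrable. At a well chosen time we can therefore replace $v$ by a bounded function. We evolve this function by the long range part of the equation and use it as the test function in the duality argument. Its boundedness gains a power of $t$ in the error caused by the phase.

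In Section~\ref{sec:main} we state the results. Section~\ref{sec:prelim} contains the estimates for the mean field, the pseudo-conformal law and the equation for $v$. The theorems are proved in Section~\ref{sec:proofs}.

\section{Main Results}\label{sec:main}

Throughout the paper $d\ge3$. We only discuss $t\to+\infty$, since the other direction follows by time reversal.

\subsubsection*{\textbf{Notations}}

\begin{itemize}
\item $D=-i\nabla$, and $\F$ is the unitary Fourier transform. $\So$ is the trace class on $L^2(\R^d)$.

\item For $0\le\gamma\in\So$, the momentum density $n_\gamma$ is the density of $\F\gamma\F^*$. We set
\[
\mathcal M(\gamma)=\tr\gamma+\tr(|x|\gamma|x|)+\tr(|D|\gamma|D|).
\]

\item A system of orbitals $u=(u_n)_{n\ge1}$ is regarded as a function with values in $\ell^2$. We write $|\cdot|$ and $(\cdot,\cdot)$ for the norm and the inner product of $\ell^2$, the latter being antilinear in the first entry. The spaces $L^2$, $H^{\pm1}$ consist of $\ell^2$-valued functions, and $\langle f,g\rangle=\int(f,g)\,dx$.

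\item $\Sigma$ is the space with norm $\|u\|_\Sigma^2=\|u\|_2^2+\||x|u\|_2^2+\|\nabla u\|_2^2$.

\item $\gamma_u=\sum_n|u_n\rangle\langle u_n|$. Its density is $|u|^2$, its nonzero eigenvalues are those of the Gram matrix $(\int\overline{u_m}u_n\,dx)_{m,n}$, and
\begin{align}
\|\gamma_u-\gamma_{u'}\|_{\So}\le(\|u\|_2+\|u'\|_2)\|u-u'\|_2. \label{trace}
\end{align}
\end{itemize}

\subsubsection*{\textbf{The Hamiltonian and the equations}}

Let $A\in L^2_{\mathrm{loc}}(\R^d;\R^d)$ and $V\in L^1_{\mathrm{loc}}(\R^d;\R)$. Set $\tilde A=A+(x\cdot\nabla)A$, $\tilde V=2V+x\cdot\nabla V$ and
\[
h(f)=\|(D+A)f\|_2^2+\int V|f|^2dx,\qquad
\tilde h(f)=2\re\langle(D+A)f,\tilde Af\rangle+\int\tilde V|f|^2dx .
\]
The corresponding Hermitian forms are denoted by $h(f,g)$ and $\tilde h(f,g)$.

\begin{assump}\label{ass}
$H=(D+A)^2+V+Z/|x|$, where $Z\ge0$, $x\cdot A=0$, and the distributions $\tilde A,\tilde V$ are locally integrable functions. There are $C,\delta>0$ such that for all $f\in C_0^\infty(\R^d)$
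\begin{gather}
\int\big(|A|^2+|\tilde A|^2+|V|+|\tilde V|\big)|f|^2dx\le C\|\nabla f\|_2^2, \label{A1}\\
h(f)\ge\delta\|\nabla f\|_2^2,\qquad h(f)-\tilde h(f)\ge\delta\|\nabla f\|_2^2. \label{A2}
\end{gather}
\end{assump}

The operator $H$ is defined by its quadratic form, whose domain is $H^1$.

\begin{remark}
For $A=0$, the second inequality in \eqref{A2} reads $-\Delta-V-x\cdot\nabla V\ge\delta(-\Delta)$. Thus \eqref{A2} is the condition imposed on potentials of inverse square type in \cite{BM} and \cite[Corollary 2.5]{Ho}. These potentials satisfy \eqref{A1} by the Hardy and Fefferman-Phong inequalities. An example is $V=c|x|^{-2}$ with $c>-(d-2)^2/4$.

The condition $x\cdot A=0$ is a choice of gauge. If $V=0$ and $A=|x|^{-1}a(x/|x|)$ with a bounded tangent field $a$ of any size, then $\tilde h=0$, and Assumption~\ref{ass} follows from the diamagnetic and Hardy inequalities.
\end{remark}

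All the interactions in this paper are even, $C^1$ away from the origin, and satisfy
\begin{align}
0\le w(x)\lesssim|x|^{-1},\qquad|\nabla w(x)|\lesssim|x|^{-2}. \label{wgen}
\end{align}
For $\kappa\in\{0,1\}$ we define a potential, with values in the self-adjoint operators on $\ell^2$, by
\[
W[u](x)e=\int w(x-y)\big\{|u(y)|^2e-\kappa\,(u(y),e)\,u(y)\big\}dy,\qquad e\in\ell^2,
\]
and we consider the system
\begin{align}
i\partial_tu=Hu+W[u]u,\qquad u(0)=u_0\in\Sigma. \label{orb}
\end{align}
It has a unique solution in $C(\R;\Sigma)$, see Lemma~\ref{lem:law}. For $\kappa=1$ it is the Hartree-Fock system. For $\kappa=0$ the operator $\gamma_{u(t)}$ solves \eqref{H}.

Given $\gamma_0\ge0$ with $\mathcal M(\gamma_0)<\infty$, we fix an orthonormal basis $\{e_n\}$ of $L^2(\R^d)$ and put $u_{0,n}=\gamma_0^{1/2}e_n$. Then $\gamma_{u_0}=\gamma_0$ and $\|u_0\|_\Sigma^2=\mathcal M(\gamma_0)$. By the solution of \eqref{H} we mean $\gamma(t)=\gamma_{u(t)}$ with $\kappa=0$. It does not depend on the basis, because \eqref{orb} is invariant under the unitary maps of $\ell^2$.

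We can now state the main theorem.

\begin{thm}[Coulomb interaction]\label{thm:H}
Let $H$ satisfy Assumption~\ref{ass}, and let $w=|x|^{-1}$ and $M>0$. For each $\gamma_0\ge0$ with $\mathcal M(\gamma_0)\le M$ there is a unique $\gamma_+\in\So$, $\gamma_+\ge0$, with the following property. Set
\[
S(t,\xi)=t|\xi|^2+\frac{\log t}{2}\left(\frac{Z}{|\xi|}+\int\frac{n_{\gamma_+}(\eta)}{|\xi-\eta|}d\eta\right),\qquad
\gamma_{\mathrm{as}}(t)=e^{-iS(t,D)}\gamma_+e^{iS(t,D)}.
\]
Then the solution of \eqref{H} satisfies
\begin{align}
\|\gamma(t)-\gamma_{\mathrm{as}}(t)\|_{\So}\le C(\log t)^{-1/2},\qquad t\ge2, \label{mainest}
\end{align}
where $C$ depends only on $H$ and $M$. Moreover:
\begin{enumerate}[(1)]
\item $\|\langle D\rangle(\gamma(t)-\gamma_{\mathrm{as}}(t))\langle D\rangle\|_{\So}\to0$ as $t\to\infty$.
\item $\gamma_+$ and $\gamma_0$ have the same nonzero eigenvalues, with the same multiplicities, and $\int n_{\gamma_+}\log(1+n_{\gamma_+})\,d\xi\le C$.
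\item The map $\gamma_0\mapsto\gamma_+$ is continuous on $\{\gamma_0\ge0\mid\mathcal M(\gamma_0)\le M\}$ with respect to the trace norm.
\end{enumerate}
\end{thm}

\begin{remark}
The proof gives the convergence of the orbitals themselves. In particular, for every solution of \eqref{SP} with $u(0),xu(0),\nabla u(0)\in L^2(\R^d)$ there is $u_+\in H^1(\R^d)$ such that
\[
\left\|u(t)-e^{it\Delta}\exp\Big(-\frac i2\log t\,\big(|\cdot|^{-1}*|\F u_+|^2\big)(D)\Big)u_+\right\|_{H^1}\to0 .
\]
\end{remark}

We deduce Theorem~\ref{thm:H} from a result that also covers the Hartree-Fock system. Let $w=|x|^{-1}$. For $t\ge1$ define the profile $v$ by
\begin{align}
u(t,x)=(2it)^{-d/2}e^{i|x|^2/4t}\,v(t,x/2t). \label{profile}
\end{align}
For $\xi\ne0$ let $\Theta(t,\xi)$ be the unitary operator on $\ell^2$ that solves
\begin{align}
i\partial_t\Theta=\frac1{2t}B(t,\xi)\Theta,\qquad\Theta(1,\xi)=I,\qquad B(t,\xi)=\frac Z{|\xi|}+W[v(t)](\xi). \label{Theta}
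\end{align}

\begin{thm}[Hartree and Hartree-Fock systems]\label{thm:HF}
Let $H$ satisfy Assumption~\ref{ass}, and let $w=|x|^{-1}$, $\kappa\in\{0,1\}$ and $\|u_0\|_\Sigma^2\le M$. Then there is $f$ with $\langle\xi\rangle f\in L^2$ and $\int|f|^2\log(1+|f|^2)\,d\xi\le C$ such that
\begin{gather}
\|v(t)-\Theta(t)f\|_2+\|\F e^{-it\Delta}u(t)-\Theta(t)f\|_2\le C(\log t)^{-1/2},\qquad t\ge2, \label{HF1}\\
\lim_{t\to\infty}\big\||\xi|\big(\F e^{-it\Delta}u(t)-\Theta(t)f\big)\big\|_2=0. \label{HF2}
\end{gather}
Here $C$ depends only on $H$ and $M$. In particular, the rescaled density $(2t)^d|u(t,2t\xi)|^2$ and the momentum density $|\F u(t,\xi)|^2$ both converge to $|f(\xi)|^2$ in $L^1(\R^d)$.
\end{thm}

\begin{remark}
For $\kappa=1$ the operators $B(t,\xi)$ at different times need not commute, and we do not reduce $\Theta$ to an explicit function of $f$. In both theorems, finite variance and repulsivity are used in an essential way. We make no claim about attractive nuclei or data of infinite trace. We also do not prove the pointwise decay $\|u(t)\|_\infty\lesssim t^{-d/2}$ known for small data.
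\end{remark}

Finally we consider short range interactions in the semiclassical scaling. Let $0<\hbar\le1$, $P=\hbar D$ and
\begin{align}
i\hbar\partial_t\gamma=[|P|^2+w*\rho_\gamma,\gamma],\qquad0\le\gamma_0\le\hbar^d. \label{Hh}
\end{align}
A Slater determinant of $N$ fermions corresponds to $\hbar=N^{-1/d}$ and $\gamma_0=N^{-1}\Pi$, where $\Pi$ is a projection of rank $N$.

\begin{thm}[Very short range interactions]\label{thm:SR}
Let $w$ be even and $C^1$ away from the origin. Assume that for some $\epsilon>0$
\[
0\le w(x)\lesssim|x|^{-1}\langle x\rangle^{-1-\epsilon},\qquad|\nabla w(x)|\lesssim|x|^{-2}\langle x\rangle^{-\epsilon},\qquad x\cdot\nabla w(x)\le0 .
\]
Let $\gamma$ solve \eqref{Hh} with $\tr\gamma_0+\tr(|x|\gamma_0|x|)+\tr(|P|\gamma_0|P|)\le M$. Then the following hold with constants $C,c>0$ that depend only on $d$, $w$ and $M$, and not on $\hbar$.
\begin{enumerate}[(1)]
\item $\|\rho_{\gamma(t)}\|_q\le C\langle t\rangle^{-d(1-1/q)}$ for $t\ge0$ and $1\le q\le1+2/d$.
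\item $\Gamma(t)=e^{-i\hbar t\Delta}\gamma(t)e^{i\hbar t\Delta}$ has a limit $\gamma_+$ in $\So$, and for all $a,b\in\R^d$ and $t\ge1$
\[
\left|\tr\big(e^{i(a\cdot x+b\cdot P)}(\Gamma(t)-\gamma_+)\big)\right|\le C(|a|+|b|)\,t^{-c}.
\]
\end{enumerate}
\end{thm}

\begin{remark}
By (1), $\|\rho_\gamma\|_{L^p_tL^q_x}\le C$ for $2/p+d/q=d$ and $1\le q\le1+2/d$. For $N$ orthonormal orbitals $f_n$ and the unscaled time $s=\hbar t$, this says
\[
\Big\|\sum_{n=1}^N|f_n|^2\Big\|_{L^p_sL^q_x}\le CN^{\frac{q+1}{2q}} .
\]
So the nonlinear flow obeys the bound of \cite{FLLS}, with the same power of $N$, globally in time. The trace in (2) is the Fourier transform of a Wigner function. Hence scattering is uniform in $\hbar$ in the weak topology of phase space. The uniform convergence in \cite{HH} is strong and allows slower decay of $w$, but it requires small and regular data.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

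In this section $H$ satisfies Assumption~\ref{ass} and $w$ satisfies \eqref{wgen}.

\subsubsection*{\textbf{The mean field}}

Set $G[u]=|x|^{-2}*|u|^2$.

\begin{lemma}\label{lem:W}
For $u,u'\in H^1$ and $e\in\ell^2$ we have $W[u]\ge0$, $|\nabla W[u]\,e|\lesssim G[u]\,|e|$ and
\begin{align}
\|W[u]-W[u']\|_\infty&\lesssim(\|\nabla u\|_2+\|\nabla u'\|_2)\|u-u'\|_2, \label{W1}\\
\|\nabla W[u]-\nabla W[u']\|_\infty&\lesssim(\|\nabla u\|_2+\|\nabla u'\|_2)\|\nabla(u-u')\|_2, \label{W2}\\
\|G[u]\|_{2d/3}&\lesssim\|u\|_2^{3/2}\|\nabla u\|_2^{1/2}. \label{W3}
\end{align}
\end{lemma}

\begin{proof}
The operator $e\mapsto|u(y)|^2e-\kappa(u(y),e)u(y)$ lies between $0$ and $|u(y)|^2$. This gives the first two statements. The Cauchy-Schwarz and Hardy inequalities give \eqref{W1} and \eqref{W2}. By the Hardy-Littlewood-Sobolev inequality, $\|G[u]\|_{2d/3}\lesssim\|u\|_{4d/(2d-1)}^2$. Now \eqref{W3} follows from the Gagliardo-Nirenberg inequality applied to $|u|$.
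\end{proof}

The following chain rule will be used several times.

\begin{lemma}\label{lem:chain}
Let $F:H^1\to\R$ and $F':H^1\to H^1$ satisfy
\[
|F(b)-F(a)-2\re\langle F'(a),b-a\rangle|\lesssim\|b-a\|_2^2
\]
on bounded subsets of $H^1$. If $u\in C_tH^1\cap C^1_tH^{-1}$, then $\frac d{dt}F(u)=2\re\langle F'(u),\partial_tu\rangle$.
\end{lemma}

\begin{proof}
For $g=u(t+s)-u(t)$ we have $\|g\|_2^2\le\|g\|_{H^1}\|g\|_{H^{-1}}=o(s)$ as $s\to0$.
\end{proof}

\subsubsection*{\textbf{The pseudo-conformal law}}

The identities below are classical for regular potentials. We include a proof because our potentials are singular. Set
\begin{gather*}
\omega(x,y)=|u(x)|^2|u(y)|^2-\kappa|(u(x),u(y))|^2\ge0,\\
\mathcal P(u)=Z\int\frac{|u|^2}{|x|}dx+\frac12\iint w(x-y)\,\omega(x,y)\,dxdy,\\
\mathcal Q(u)=Z\int\frac{|u|^2}{|x|}dx-\frac12\iint(x-y)\cdot\nabla w(x-y)\,\omega(x,y)\,dxdy.
\end{gather*}

\begin{lemma}\label{lem:law}
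Equation \eqref{orb} has a unique solution $u\in C(\R;\Sigma)\cap C^1(\R;H^{-1})$. The norm $\|u\|_2$ and the energy $E=h(u)+\mathcal P(u)$ are conserved, and so is the Gram matrix when $\kappa=0$. For $t>0$,
\begin{align}
\||x|u(t)\|_2\le\||x|u_0\|_2+2t\sup_s\|\nabla u(s)\|_2. \label{var}
\end{align}
Set $g(t)=e^{-i|x|^2/4t}u(t)$ and $\mathcal L(t)=h(g(t))+\mathcal P(u(t))$. Then
\begin{align}
t\mathcal L'(t)=-2h(g)+\tilde h(g)-\mathcal Q(u). \label{law}
\end{align}
\end{lemma}

\begin{proof}
(Step 1) \textit{Existence.} The group $e^{-itH}$ is strongly continuous on $H^1$. By Lemma~\ref{lem:W}, $N(u)=W[u]u$ is Lipschitz on bounded subsets of $H^1$. So there is a unique local solution in $C_tH^1\cap C_t^1H^{-1}$. The mass is conserved because $W[u]$ is self-adjoint. For $\kappa=0$ all the components solve the same linear Schr\"odinger equation, so the Gram matrix is conserved.

Let $q_H$ be the form of $H$. Since $e^{itH}u\in C^1_tH^1$, we have $\frac d{dt}q_H(u,u)=2\im q_H(u,N(u))$. Lemma~\ref{lem:chain} applies to $F(u)=\frac12\iint w\,\omega$ with $F'=N$, because $\|w*|a|^2\|_\infty\lesssim\|a\|_{H^1}^2$. It gives $\frac d{dt}F(u)=-2\im q_H(u,N(u))$. Hence $E$ is conserved. As $E\ge\delta\|\nabla u\|_2^2$, the solution is global.

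\noindent(Step 2) \textit{The variance.} For real $m\in W^{1,\infty}$, Lemma~\ref{lem:chain} gives
\[
\frac d{dt}\int m|u|^2dx=2\im h(mu,u)=2\int\nabla m\cdot\re(u,(D+A)u)\,dx .
\]
Take $m=\min(|x|,R)^2$, use $x\cdot A=0$ and let $R\to\infty$. We obtain \eqref{var} and
\[
I'=4J,\qquad\text{where } I=\||x|u\|_2^2,\quad J=\re\langle xu,Du\rangle .
\]
Thus $|x|u$ is weakly continuous in $L^2$ and its norm is continuous, so $u\in C(\R;\Sigma)$.

\noindent(Step 3) \textit{The virial identity.} Let $T_\lambda f=\lambda^{d/2}f(\lambda\,\cdot)$, and let $q$ be the form of $H+W[u(t)]$. For $a,b\in\Sigma$ the function $\lambda\mapsto q(T_\lambda a,T_\lambda b)$ is $C^1$. Its derivative is $\lambda^{-1}\dot q(T_\lambda a,T_\lambda b)$, where
\[
\dot q(a,b)=2h(a,b)-\tilde h(a,b)+\big\langle a,\big(Z|x|^{-1}-x\cdot\nabla W[u(t)]\big)b\big\rangle .
\]
This follows by changing variables and differentiating the dilated potentials. The form $\dot q$ is bounded on $\Sigma$ by \eqref{A1} and \eqref{W2}. By the equation,
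\[
\frac d{dt}\langle u,T_\lambda u\rangle=i\big\{q(u,T_\lambda u)-q(T_{1/\lambda}u,u)\big\}=i\int_1^\lambda\dot q(T_{\nu/\lambda}u,T_\nu u)\frac{d\nu}\nu .
\]
We integrate in $t$, divide by $\lambda-1$ and let $\lambda\to1$. Since $u\in\Sigma$, we have $\langle u,(T_\lambda-1)u\rangle/(\lambda-1)\to iJ$. Hence $J'=\dot q(u,u)$. Symmetrizing the term containing $W$ in $x$ and $y$, we get
\[
J'=2h(u)-\tilde h(u)+\mathcal Q(u).
\]

\noindent(Step 4) \textit{Conclusion.} From $x\cdot A=0$ we also have $x\cdot\tilde A=0$. Therefore
\[
h(g)=h(u)-\frac Jt+\frac I{4t^2},\qquad\tilde h(g)=\tilde h(u).
\]
Thus $\mathcal L=E-J/t+I/4t^2$ and $t\mathcal L'=-J'+2J/t-I/2t^2$, which is \eqref{law}.
\end{proof}

\subsubsection*{\textbf{The equation for the profile}}

Let $w=|x|^{-1}$. Denote by $h_\lambda$ the form $h$ with $A,V$ replaced by $A_\lambda=\lambda A(\lambda\,\cdot)$ and $\lambda^2V(\lambda\,\cdot)$. Condition \eqref{A1} is invariant under this scaling. Hence, uniformly in $\lambda>0$,
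\begin{align}
\|(D+A_\lambda)b\|_2\lesssim\|\nabla b\|_2,\qquad|h_\lambda(a,b)|\lesssim\|\nabla a\|_2\|\nabla b\|_2. \label{hl}
\end{align}

\begin{lemma}\label{lem:v}
The profile $v$ belongs to $C([1,\infty);\Sigma)\cap C^1([1,\infty);H^{-1})$, and for $a\in H^1$
\begin{align}
i\langle a,\partial_tv\rangle=\frac1{4t^2}h_{2t}(a,v)+\frac1{2t}\langle a,B(t)v\rangle . \label{veq}
\end{align}
Moreover $\|\nabla v\|_2=2t\|\nabla g\|_2$ and $\F e^{-it\Delta}u(t)=e^{i\Delta/4t}v(t)$.
\end{lemma}

\begin{proof}
Since $x\cdot A=0$,
\[
e^{-i|x|^2/4t}(D+A)^2e^{i|x|^2/4t}=(D+A)^2+\frac{x\cdot D+D\cdot x}{2t}+\frac{|x|^2}{4t^2}.
\]
The last two terms are also produced when $i\partial_t$ falls on the dilation and on the phase in \eqref{profile}, so they cancel. By homogeneity, $W[u](2t\xi)=(2t)^{-1}W[v](\xi)$. This proves \eqref{veq} for smooth compactly supported $a$. The right hand side of \eqref{veq} defines a continuous $H^{-1}$-valued function of $t$, which gives the regularity and the general case. The last two identities follow from \eqref{profile} and the kernel of $e^{it\Delta}$.
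\end{proof}

For Theorem~\ref{thm:SR} we also need the Lieb-Thirring inequality \cite{LT}, in the form
\begin{align}
\int|u|^{2+4/d}dx\le C_d\|\hbar\nabla u\|_2^2\qquad\text{whenever }\gamma_u\le\hbar^d. \label{LT}
\end{align}

\section{Proofs of main theorems}\label{sec:proofs}

Until the proof of Theorem~\ref{thm:SR}, we take $w=|x|^{-1}$ and $\|u_0\|_\Sigma^2\le M$. Implicit constants depend only on $H$ and $M$. We write
\[
\rho(t,\xi)=|v(t,\xi)|^2,\qquad k(t)=\|\nabla v(t)\|_2 .
\]

\begin{lemma}\label{lem:k}
We have $k(t)^2\lesssim t$ for $t\ge1$, and $\int_1^\infty k(t)^2t^{-2}dt\lesssim1$.
\end{lemma}

\begin{proof}
For the Coulomb interaction $\mathcal Q=\mathcal P$. Hence \eqref{law} and \eqref{A2} give
\[
(t\mathcal L)'=-\big(h(g)-\tilde h(g)\big)\le-\frac{\delta k^2}{4t^2},\qquad t\mathcal L\ge\frac{\delta k^2}{4t}.
\]
By the conservation of energy and \eqref{var}, $\mathcal L(1)\lesssim1$. Integrating, we obtain both estimates.
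\end{proof}

The next proposition is the key step.

\begin{proposition}[Entropy bound]\label{prop:ent}
For all $t\ge1$ we have $\int\rho(t)\log(1+\rho(t))\,d\xi\lesssim1$.
\end{proposition}

\begin{proof}
For $L>0$ set
\[
\beta_L(r)=\int_0^r\log(1+\min(r',L))\,dr',\qquad F_L(v)=\int\beta_L(|v|^2)\,d\xi .
\]
The map $e\mapsto\beta_L'(|e|^2)e$ is Lipschitz on $\ell^2$. So Lemma~\ref{lem:chain} applies with $F_L'(v)=mv$, where $m=\beta_L'(\rho)$. We insert $a=mv$ in \eqref{veq}. Since $m$ is real and $B$ is self-adjoint, the only term that survives is the one in which a derivative falls on $m$:
\[
\frac d{dt}F_L(v)=\frac1{2t^2}\int\nabla m\cdot\re(v,(D+A_{2t})v)\,d\xi .
\]
We have $|\nabla m|\le|\nabla\rho|/(1+\rho)$ and $|\nabla\rho|\le2|v||\nabla v|$. Thus $|\nabla m||v|\le2|\nabla v|$, and \eqref{hl} gives
\[
\left|\frac d{dt}F_L(v)\right|\le\frac1{t^2}\|\nabla v\|_2\|(D+A_{2t})v\|_2\lesssim\frac{k(t)^2}{t^2}
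\]
uniformly in $L$. The right hand side is integrable by Lemma~\ref{lem:k}. By the Sobolev inequality, $F_L(v(1))\lesssim\int\rho(1)^{1+2/d}d\xi\lesssim1$. Hence $F_L(v(t))\lesssim1$. We let $L\to\infty$ and use $\int_0^r\log(1+r')\,dr'\ge\frac12r\log(1+r)$.
\end{proof}

Next we approximate $v$, on a whole half-line of times, by a solution of the equation without dispersion.

\begin{proposition}\label{prop:test}
For every $T\ge2$ there is $\psi_T\in L^2$ such that
\[
\sup_{t\ge T}\|v(t)-\Theta(t)\psi_T\|_2^2\lesssim\frac1{\log T},\qquad\|\nabla(\Theta(T)\psi_T)\|_2\lesssim T^{1/3}.
\]
\end{proposition}

\begin{proof}
(Step 1) \textit{Choice of a starting time.} Set
\[
R(s)=k(s)\int_s^\infty k(t)t^{-2}dt,\qquad\alpha(\tau)=e^{-\tau/2}k(e^\tau).
\]
Then $R(e^\tau)=\alpha(\tau)\int_\tau^\infty e^{-(\tau'-\tau)/2}\alpha(\tau')\,d\tau'$. By Young's inequality and Lemma~\ref{lem:k},
\[
\int_1^\infty R(s)\frac{ds}s\le2\int_0^\infty\alpha(\tau)^2d\tau=2\int_1^\infty\frac{k(t)^2}{t^2}dt\lesssim1 .
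\]
Hence there is $t_0\in[T^{1/4},T^{1/2}]$ with
\begin{align}
R(t_0)\lesssim1/\log T. \label{t0}
\end{align}

\noindent(Step 2) \textit{Truncation.} Put $\Lambda=T^{1/64}$. Fix a smooth function $0\le\chi\le1$ with $\chi=0$ for $|\xi|\le1$ and $\chi=1$ for $|\xi|\ge2$. Define
\[
\phi_0(\xi)=\chi(\Lambda\xi)\min\left(1,\frac\Lambda{|v(t_0,\xi)|}\right)v(t_0,\xi).
\]
Then $|\phi_0|\le\min(\Lambda,|v(t_0)|)$. The projection of $\ell^2$ onto a ball is $1$-Lipschitz, and $|\nabla(\chi(\Lambda\xi))|\lesssim|\xi|^{-1}$. So the Hardy inequality gives $\|\nabla\phi_0\|_2\lesssim k(t_0)$. By Proposition~\ref{prop:ent} and $d\ge3$,
\begin{align}
\|v(t_0)-\phi_0\|_2^2\le\int_{\{\rho(t_0)>\Lambda^2\}}\rho(t_0)\,d\xi+\Lambda^2\big|\{|\xi|\le2/\Lambda\}\big|\lesssim\frac1{\log T}. \label{init}
\end{align}

\noindent(Step 3) \textit{The test function.} Set $\psi_T=\Theta(t_0)^*\phi_0$ and $\phi(t)=\Theta(t)\psi_T$. Then
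\[
i\partial_t\phi=\frac1{2t}B(t)\phi,\qquad\phi(t_0)=\phi_0,\qquad|\phi(t,\xi)|=|\phi_0(\xi)| .
\]
By Lemma~\ref{lem:W}, $B(t)$ is a norm continuous family of bounded operators on the space of $H^1$ functions that vanish for $|\xi|<1/\Lambda$. Hence $\phi\in C^1([t_0,\infty);H^1)$. We differentiate the equation in $\xi$ and use that $B$ is self-adjoint. This gives
\[
\|\nabla\phi(t)\|_2\lesssim\|\nabla\phi_0\|_2+\int_{t_0}^t\Big\|\big(Z|\xi|^{-2}+G[v(s)]\big)\phi_0\Big\|_2\frac{ds}s .
\]
We have $\||\xi|^{-2}\phi_0\|_2\lesssim\Lambda^2$. Let $1/r=1/2-3/(2d)$, so that $2<r\le\infty$ and $\|\phi_0\|_r\lesssim\Lambda$. By \eqref{W3} and Lemma~\ref{lem:k},
\[
\|G[v(s)]\phi_0\|_2\le\|G[v(s)]\|_{2d/3}\|\phi_0\|_r\lesssim\Lambda k(s)^{1/2}\lesssim\Lambda s^{1/4}.
\]
Therefore
\begin{align}
\|\nabla\phi(t)\|_2\lesssim k(t_0)+\Lambda^2t^{1/4},\qquad t\ge t_0. \label{gradphi}
\end{align}
Since $k(t_0)\lesssim T^{1/4}$, the right hand side is $O(T^{9/32})$ at $t=T$. This proves the second assertion.

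\noindent(Step 4) \textit{Duality.} In the derivative of $\langle\phi,v\rangle$ the terms containing $B$ cancel, and \eqref{veq} leaves
\[
\frac d{dt}\langle\phi(t),v(t)\rangle=-\frac i{4t^2}h_{2t}(\phi(t),v(t)).
\]
By \eqref{hl}, \eqref{gradphi}, \eqref{t0} and $k(t)\lesssim t^{1/2}$,
\[
\int_{t_0}^\infty\left|\frac d{dt}\langle\phi,v\rangle\right|dt\lesssim R(t_0)+\Lambda^2\int_{t_0}^\infty t^{-5/4}dt\lesssim\frac1{\log T}+T^{-1/32}.
\]
The norms $\|v(t)\|_2$ and $\|\phi(t)\|_2$ are constant. Hence for $t\ge t_0$
\[
\|v(t)-\phi(t)\|_2^2=\|v(t_0)-\phi_0\|_2^2-2\re\int_{t_0}^t\frac d{ds}\langle\phi,v\rangle\,ds\lesssim\frac1{\log T},
\]
where we used \eqref{init}.
\end{proof}

We shall use one more consequence of \eqref{veq}. For real $m\in W^{1,\infty}$, Lemma~\ref{lem:chain} and \eqref{hl} give
\begin{align}
\left|\frac d{dt}\int m\rho\,d\xi\right|=\frac1{2t^2}\left|\int\nabla m\cdot\re(v,(D+A_{2t})v)\,d\xi\right|\lesssim t^{-3/2}\big\||\nabla m|\,v\big\|_2. \label{flux}
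\end{align}

\begin{proof}[Proof of Theorem~\ref{thm:HF}]
By Proposition~\ref{prop:test}, $\|\Theta(t)^*v(t)-\psi_T\|_2\lesssim(\log T)^{-1/2}$ for $t\ge T$. Hence $\Theta(t)^*v(t)$ has a limit $f$ in $L^2$, and $\|f-\psi_T\|_2\lesssim(\log T)^{-1/2}$. This bounds the first term in \eqref{HF1}. In particular $\rho(t)\to|f|^2$ in $L^1$. The entropy bound for $|f|^2$ follows from Proposition~\ref{prop:ent} and Fatou's lemma.

For the second term in \eqref{HF1}, put $\phi=\Theta(T)\psi_T$. By Lemma~\ref{lem:v},
\[
\|\F e^{-iT\Delta}u(T)-v(T)\|_2\le2\|v(T)-\phi\|_2+\|(e^{i\Delta/4T}-1)\phi\|_2 .
\]
The last norm is $\lesssim T^{-1/2}\|\nabla\phi\|_2\lesssim T^{-1/6}$. This proves \eqref{HF1}.

It remains to prove \eqref{HF2}. We apply \eqref{flux} with $m=\min((|\xi|-R)_+,R')^2$ and let $R'\to\infty$. For $t\ge t_1\ge1$ we obtain
\[
\|(|\xi|-R)_+v(t)\|_2\le\|(|\xi|-R)_+v(t_1)\|_2+Ct_1^{-1/2}.
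\]
Letting first $R\to\infty$ and then $t_1\to\infty$, we see that
\[
\lim_{R\to\infty}\limsup_{t\to\infty}\|(|\xi|-R)_+v(t)\|_2=0 .
\]
Together with $\rho(t)\to|f|^2$ in $L^1$, this shows that $|\xi|f\in L^2$ and $\||\xi|v(t)\|_2\to\||\xi|f\|_2$.

Put $y(t)=\F e^{-it\Delta}u(t)$. Then $\||\xi|y\|_2=\|Du\|_2$ and $\||\xi|v\|_2=\|(x/2t)u\|_2$. Since $\|(D-x/2t)u\|_2=k(t)/2t\to0$, we get $\||\xi|y(t)\|_2\to\||\xi|f\|_2$. Now
\[
\||\xi|(y-\Theta f)\|_2^2=\||\xi|y\|_2^2-\||\xi|f\|_2^2-2\re\big\langle|\xi|\Theta f,|\xi|(y-\Theta f)\big\rangle .
\]
The part of the inner product over $|\xi|\le R$ tends to zero by \eqref{HF1}. The remaining part is at most $C\||\xi|f\|_{L^2(|\xi|>R)}$, because $|\Theta f|=|f|$. This proves \eqref{HF2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:H}]
Here $\kappa=0$. Set $\Phi(t)=|\xi|^{-1}*\rho(t)$ and $\Phi_+=|\xi|^{-1}*|f|^2$. Then $\Theta=e^{-i\theta}$ with
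\[
\theta(t,\xi)=\int_1^t\left(\frac Z{|\xi|}+\Phi(s,\xi)\right)\frac{ds}{2s}.
\]

\noindent(Step 1) \textit{The phase.} We use the norm
\[
\|r\|_*=\sup\Big\{\int|r\psi|\,d\xi\ \Big|\ \|\psi\|_1+\|\psi\|_\infty\le1\Big\},
\]
which is equivalent to the norm of $L^1+L^\infty$. Since $d\ge3$, both $|\xi|^{-1}$ and $|\xi|^{-2}$ belong to $L^1+L^\infty$. Thus $m=|\xi|^{-1}*\psi$ satisfies $\|m\|_{W^{1,\infty}}\lesssim\|\psi\|_1+\|\psi\|_\infty$. Integrating \eqref{flux} over $[t,\infty)$, we find
\[
\left|\int\psi\,(\Phi(t)-\Phi_+)\,d\xi\right|=\left|\int m\,(\rho(t)-|f|^2)\,d\xi\right|\lesssim t^{-1/2}(\|\psi\|_1+\|\psi\|_\infty)
\]
for every real $\psi$. Hence
\begin{align}
\|\Phi(t)-\Phi_+\|_*\lesssim t^{-1/2}. \label{Phi}
\end{align}
It follows that $r(t)=\int_t^\infty(\Phi(s)-\Phi_+)\frac{ds}{2s}$ is well defined, that $\|r(t)\|_*\lesssim t^{-1/2}$, and that
\[
\theta(t)=\frac{\log t}2\left(\frac Z{|\xi|}+\Phi_+\right)+r(1)-r(t).
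\]
For any real function $r$ and any $\Lambda\ge2$, the entropy bound for $|f|^2$ gives
\begin{align}
\|(e^{ir}-1)f\|_2^2\le2\int|r|\min(|f|^2,\Lambda)\,d\xi+4\int_{\{|f|^2>\Lambda\}}|f|^2d\xi\lesssim\Lambda\|r\|_*+\frac1{\log\Lambda}. \label{phase}
\end{align}
With $r=r(t)$ and $\Lambda=2t^{1/4}$, the right hand side is $O(1/\log t)$.

\noindent(Step 2) \textit{The asymptotic state.} Set $u_+=\F^*(e^{-ir(1)}f)$ and $\gamma_+=\gamma_{u_+}$. Then $n_{\gamma_+}=|f|^2$. By \eqref{HF1} and Step 1,
\begin{align}
\|u(t)-e^{-iS(t,D)}u_+\|_2\lesssim(\log t)^{-1/2}. \label{orbconv}
\end{align}
Now \eqref{mainest} follows from \eqref{trace}. Since $|\xi|f\in L^2$ and $\|(e^{ir(t)}-1)f\|_2\to0$, we also have $\||\xi|(e^{ir(t)}-1)f\|_2\to0$. With \eqref{HF2}, this shows that the difference in \eqref{orbconv} tends to zero in $H^1$, and (1) follows.

The Gram matrix of $u(t)$ is conserved, and $e^{-iS(t,D)}$ acts as the same unitary operator on every component. So $u_+$ and $u_0$ have the same Gram matrix. Together with the entropy bound, this proves (2).

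If $\gamma_+$ is any operator that satisfies \eqref{mainest}, then $n_{\gamma_+}=\lim_{t\to\infty}n_{\gamma(t)}$ in $L^1$. This determines $S$, and then \eqref{mainest} determines $\gamma_+$. Thus $\gamma_+$ is unique.

\noindent(Step 3) \textit{Continuity.} By the Powers-St\o rmer inequality, the orbitals attached to $\gamma_0$ and $\gamma_0'$ satisfy $\|u_0-u_0'\|_2^2\le\|\gamma_0-\gamma_0'\|_{\So}$. By \eqref{W1} and Gronwall's inequality,
\[
\|u(t)-u'(t)\|_2\le e^{Ct}\|u_0-u_0'\|_2 .
\]
Using \eqref{W1} again, we see that for fixed $t$ the function $\Theta(t)^*v(t)\in L^2$ depends continuously on $\gamma_0$. The convergence in \eqref{HF1} is uniform for $\mathcal M(\gamma_0)\le M$, so $f$ depends continuously on $\gamma_0$ as well.

Since $\||\xi|^{-1}*\sigma\|_*\lesssim\|\sigma\|_1$, the functions $\Phi(t)$ and $\Phi_+$ depend continuously on $\gamma_0$ in the norm $\|\cdot\|_*$. By \eqref{Phi} and dominated convergence, so does $r(1)$. Finally \eqref{phase} shows that $u_+$ depends continuously on $\gamma_0$, and \eqref{trace} gives (3).
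\end{proof}

We turn to the short range case. As in the decay estimates of Illner-Rein \cite{IR} and Perthame \cite{Pe} for the Vlasov-Poisson system, and in \cite{La}, we bound the density by moments of $x-2tP$. The additional point is that, for our interactions, the Pauli principle makes the potential energy of higher order than the kinetic part of $\mathcal L$.

\begin{proof}[Proof of Theorem~\ref{thm:SR}]
Implicit constants now depend only on $d$, $w$ and $M$. The substitution $s=\hbar t$ reduces \eqref{Hh} to \eqref{H} with $H=-\Delta$ and the interaction $\hbar^{-2}w$. So Lemma~\ref{lem:law} applies. Write $\gamma(t)=\gamma_{u(t)}$ and $\rho=|u|^2$. Since the Gram matrix is conserved, $\gamma(t)\le\hbar^d$. Set
\[
K(t)=\|(P-x/2t)u\|_2^2,\qquad\mathcal P(t)=\frac12\int(w*\rho)\rho\,dx,\qquad\mathcal L=K+\mathcal P .
\]
Because $x\cdot\nabla w\le0$, the law \eqref{law} gives
\begin{align}
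t\mathcal L'\le-2K. \label{SRlaw}
\end{align}

We apply \eqref{LT} to $u$ and to $e^{-i|x|^2/4\hbar t}u$, and interpolate with the mass. This yields
\begin{align}
\|\rho\|_q\lesssim\min(\|Pu\|_2^2,K)^{\frac d2(1-\frac1q)},\qquad1\le q\le1+\frac2d. \label{SRLT}
\end{align}
Choose $r$ with $\max(\frac{d+2}4,\frac d{2+\epsilon})<r<\frac d2$. Then $w,\nabla w\in L^r$. Put $\mu=\frac d{2r}>1$ and $\frac1{q_0}=1-\frac1{2r}$, so that $q_0\le1+2/d$. By Young's inequality and \eqref{SRLT},
\begin{align}
\mathcal P+\|\nabla w*\rho\|_{q_0'}\|\rho\|_{q_0}\lesssim\|\rho\|_{q_0}^2\lesssim\min(\|Pu\|_2^2,K)^\mu. \label{SRpot}
\end{align}
In particular the initial energy is bounded uniformly in $\hbar$. Hence $\|Pu(t)\|_2\lesssim1$, and $\mathcal L(1)\lesssim1$ by \eqref{var}.

By \eqref{SRlaw}, $K\le\mathcal L\lesssim1$ for $t\ge1$. Then \eqref{SRpot} gives $\mathcal L\lesssim K$. Using \eqref{SRlaw} again, we get $\mathcal L\lesssim t^{-c_0}$ for some $c_0>0$. Consequently
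\[
(t^2\mathcal L)'\le2t\mathcal P\lesssim t\mathcal L^\mu\lesssim t^{-1-c_0(\mu-1)}\,t^2\mathcal L .
\]
Gronwall's inequality shows that $t^2K\le t^2\mathcal L\lesssim1$ for $t\ge1$. Now (1) follows from \eqref{SRLT}.

For (2), set $X(t)=\tr(e^{i(a\cdot x+b\cdot P)}\Gamma(t))$, $b_t=b-2ta$ and $U=w*\rho$. The equation gives
\[
X'(t)=\frac i\hbar\big\langle u,[U,e^{i(a\cdot x+b_t\cdot P)}]u\big\rangle .
\]
Up to a factor of modulus one, $e^{i(a\cdot x+b_t\cdot P)}$ is the translation by $\hbar b_t$. By H\"older's inequality and \eqref{SRpot}, for $t\ge1$
\begin{align*}
|X'(t)|&\le\frac1\hbar\int|U(x+\hbar b_t)-U(x)|\,|u(x)|\,|u(x+\hbar b_t)|\,dx\\
&\le|b_t|\,\|\nabla U\|_{q_0'}\|\rho\|_{q_0}\lesssim(|a|+|b|)\,t^{1-2\mu}.
\end{align*}
Thus $X(t)$ converges, with an error $O((|a|+|b|)t^{2-2\mu})$.

Finally, $\tr((|x|^2+|P|^2)\Gamma(t))=4t^2K+\|Pu\|_2^2\lesssim1$. The harmonic oscillator has compact resolvent and $\Gamma(t)\ge0$, so $\{\Gamma(t)\}_{t\ge1}$ is precompact in $\So$ for each $\hbar$. A trace class operator is determined by its traces against the operators $e^{i(a\cdot x+b\cdot P)}$. Hence $\Gamma(t)$ has exactly one limit point $\gamma_+$, and (2) holds with $c=2\mu-2$.
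\end{proof}

\end{document}
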